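\documentclass{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\conv}{\operatorname{conv}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\begin{document}

\title[The sharp Rogers-Shephard inequality for sums]{The sharp Rogers-Shephard inequality for the sum of two convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine, in every dimension, the best constant in the inequality $|K\cap L||K+L|\leq c_n|K||L|$ for convex bodies in $\R^n$. It has order $4^n/n$, and it is also the best constant in the Rogers-Shephard inequality for two origin-symmetric bodies. The main step is to show that, among all pairs of convex bodies with prescribed mixed volumes, a pair of coordinate simplices has the largest intersection. We also deduce an asymptotically sharp inequality for convex hulls and a reverse stability estimate for the Brunn-Minkowski inequality with the optimal dependence on the dimension.
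\end{abstract}
\maketitle

\section{Introduction and notation}

Throughout the paper, convex bodies are compact convex subsets of $\R^n$ with interior points, $|\cdot|$ stands for volume, and $K\pm L=\{x\pm y:x\in K,\ y\in L\}$. In 1958 Rogers and Shephard \cite{RS} showed that any two convex bodies $K,L\subseteq\R^n$ satisfy
\begin{equation}\label{eq:RS}
|K\cap L||K-L|\leq\binom{2n}{n}|K||L|.
\end{equation}
Equality holds exactly when $K=L$ is a simplex (see \cite{AJV}). The companion estimate for convex hulls (see \cite{RS}, \cite{AEFO}) says that, if both bodies contain the origin, then
\begin{equation}\label{eq:RShull}
|K\cap L||\conv(K\cup(-L))|\leq 2^n|K||L|.
\end{equation}
Here too simplices are extremal. For origin-symmetric bodies the minus signs disappear and simplices are excluded, so one expects smaller constants.

One may also drop the minus sign without assuming any symmetry. This was recently done for the reverse of \eqref{eq:RS}. By the work of Spingarn \cite{Sp} and of V. Milman and Pajor \cite{MP}, bodies with a common barycenter satisfy $|K||L|\leq|K\cap L||K-L|$, and E. Milman, Nakamura and Tsuji \cite{MNT} proved that they also satisfy
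$$
|K||L|\leq|K\cap L||K+L|.
$$

As for the upper bound, let $V$ denote the mixed volume, with $K[j]$ standing for $j$ copies of $K$. The reverse Khovanskii-Teissier inequality of Lehmann and Xiao \cite{LX} reads
\begin{equation}\label{eq:LX}
|M|\,V(K[j],L[n-j])\leq\binom{n}{j}V(K[j],M[n-j])\,V(M[j],L[n-j]).
\end{equation}
Taking $M=K\cap L$ and summing over $j$, one sees that \eqref{eq:RS} remains true with $K+L$ in place of $K-L$. Artstein-Avidan, Chor and Ostrover \cite[Proposition 5.1]{ACO} refined \eqref{eq:LX} and obtained, for $n\geq2$,
\begin{multline}\label{eq:ACO}
|K\cap L||K+L|\leq\left(\binom{2n}{n}-1\right)|K||L|\\
-\left(\binom{2n}{n}-2^n-1\right)|K\cap L|\sqrt{|K||L|}.
\end{multline}
Hence $\binom{2n}{n}$ is not the best constant for the sum. As far as we know, neither the value nor the order of growth of the best constant had been determined, even for symmetric bodies.

We settle this problem in all dimensions. Put
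$$
p=\left\lfloor\frac n2\right\rfloor,\qquad q=\left\lceil\frac n2\right\rceil,\qquad c_n=\binom{2p}{p}\binom{2q}{q}.
$$

\begin{thm}\label{thm:sum}
Let $K,L\subseteq\R^n$ be convex bodies. Then
$$
|K\cap L||K+L|\leq c_n|K||L|.
$$
For every $n$ the constant $c_n$ is best possible, even among origin-symmetric cross-polytopes. For $n\geq3$ the inequality is always strict.
\end{thm}

\begin{cor}
The best constant in the Rogers-Shephard inequality \eqref{eq:RS}, restricted to origin-symmetric convex bodies, is $c_n$.
\end{cor}

\begin{rmk}
For $n=2,3,4,5$ we have $c_n=4,12,36,120$, while $\binom{2n}{n}=6,20,70,252$. As $n\to\infty$,
$$
c_n\sim\frac{2}{\pi}\cdot\frac{4^n}{n},\qquad \binom{2n}{n}\sim\frac{4^n}{\sqrt{\pi n}}.
$$
The constant in \eqref{eq:LX} is sharp for each $j$. The gain comes from treating all the mixed volumes of $K$ and $L$ at once.
\end{rmk}

To state the result behind Theorem \ref{thm:sum} we need further notation. We write $V_j(K,L)=V(K[j],L[n-j])$, so that $V_0(K,L)=|L|$, $V_n(K,L)=|K|$ and
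$$
|K+L|=\sum_{j=0}^n\binom{n}{j}V_j(K,L).
$$
By the Alexandrov-Fenchel inequality, the ratios $V_j(K,L)/V_{j-1}(K,L)$ are non-increasing in $j$. We refer to \cite{Sc} for this and the other basic properties of mixed volumes. If $e_1,\dots,e_n$ is the canonical basis and $r=(r_1,\dots,r_n)$ has positive entries, we set
$$
S=\conv\{0,e_1,\dots,e_n\},\qquad S_r=\conv\{0,r_1e_1,\dots,r_ne_n\}.
$$
Shephard \cite{Sh} showed that every non-increasing positive sequence of ratios occurs. It is realized by the pair $(S_r,S)$, see Lemma \ref{lem:Shephard}. We prove that this pair has the largest intersection that its mixed volumes allow.

\begin{thm}\label{thm:comparison}
Let $K,L\subseteq\R^n$ be convex bodies and let $r_j=V_j(K,L)/V_{j-1}(K,L)$ for $1\leq j\leq n$. Then
$$
\frac{|K\cap L|}{|L|}\leq\frac{|S_r\cap S|}{|S|}.
$$
\end{thm}

Thus the largest possible value of $|K\cap L|$ is known for every admissible sequence $V_0(K,L),\dots,V_n(K,L)$. We give two more applications. The first one shows that, without the minus sign, the constant in \eqref{eq:RShull} also drops by a factor of order $\sqrt n$.

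\begin{thm}\label{thm:hull}
Let $h_n$ be the best constant in the inequality
$$
|K\cap L||\conv(K\cup L)|\leq h_n|K||L|,
$$
either for all convex bodies in $\R^n$ or for the origin-symmetric ones. In both cases
$$
\binom{n}{p}\leq h_n\leq\left(1+O\left(\frac{\log n}{n}\right)\right)\binom{n}{p}.
$$
\end{thm}

The second one bounds the deficit in the Brunn-Minkowski inequality from above in terms of the symmetric difference $K\triangle L$.

\begin{thm}\label{thm:stability}
Let $K,L\subseteq\R^n$ be convex bodies with $|K|=|L|=1$ and $|K\cap L|>0$. Then
$$
\log\left|\frac{K+L}{2}\right|\leq\max_{0\leq j\leq n}\log V_j(K,L)\leq\sqrt n\,\tan\left(\frac{\pi}{4}|K\triangle L|\right).
$$
\end{thm}

\begin{rmk}
When $|K\triangle L|$ is small, \eqref{eq:ACO} bounds the left-hand side by $|K\triangle L|$ times a factor of order $2^n/\sqrt n$. Theorem \ref{thm:stability} lowers this factor to $\frac\pi4\sqrt n$. At the end of the paper we check that it cannot be smaller than $\frac12(\sqrt n-1)$.
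\end{rmk}

The proof of Theorem \ref{thm:comparison} is an induction on the dimension which uses the Newton-Okounkov bodies of \cite{KK} and \cite{LM}. These were applied to \eqref{eq:LX} by Jiang and Li \cite{JL} and to related inequalities by Wilms \cite{W}. Our argument alternates between the two bodies. Hypersurfaces associated with $L$ turn $L$ into a simplex. The inner parallel bodies of $K$ and $L$ relative to $K$ are then homothets of $K$ and $L$, and a hypersurface associated with $K$ lowers the dimension.

Section \ref{sec:lemmas} contains the auxiliary results. Theorem \ref{thm:comparison} is proved in Section \ref{sec:comparison}, and Theorems \ref{thm:sum}, \ref{thm:hull} and \ref{thm:stability} are deduced from it in Section \ref{sec:estimates}.

\section{Technical lemmas}\label{sec:lemmas}

We begin with three geometric lemmas. If $F\subseteq\R^n$ is a $j$-dimensional subspace and $P\subseteq F$, $Q\subseteq F^\perp$ are compact convex sets, then $|sP+Q|=s^j|P|_j|Q|_{n-j}$, where the subscripts indicate the dimension in which volume is taken. Therefore
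\begin{equation}\label{eq:orthogonal}
\binom{n}{j}V(P[j],Q[n-j])=|P|_j|Q|_{n-j}.
\end{equation}

The first lemma goes back to Shephard \cite{Sh}. We include a short proof.

\begin{lemma}\label{lem:Shephard}
If $r_1\geq\dots\geq r_n>0$, then $n!\,V_j(S_r,S)=r_1\cdots r_j$ for $0\leq j\leq n$.
\end{lemma}

\begin{proof}
Monotonicity of mixed volumes and \eqref{eq:orthogonal}, with $F$ spanned by $e_1,\dots,e_j$, give $n!\,V_j(S_r,S)\geq r_1\cdots r_j$. It is then enough to show that
\begin{equation}\label{eq:cells}
|S_r+S|\leq\sum_{j=0}^n\frac{r_1\cdots r_j}{j!(n-j)!}.
\end{equation}
Write $x\in S_r+S$ as $\sum_i(r_i\alpha_i+\beta_i)e_i$ with $\alpha,\beta\in S$ and $\sum_i i\beta_i$ as large as possible. If $\alpha=0$, then $x\in S$. Otherwise let $j$ be the last index with $\alpha_j>0$. We have $\sum_i\beta_i=1$, since otherwise we could increase $\beta_j$ at the expense of $\alpha_j$. Also $\beta_i=0$ for $i<j$, since otherwise we could add $\varepsilon(1/r_i,-1,-1/r_j,1)$ to $(\alpha_i,\beta_i,\alpha_j,\beta_j)$. Hence
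$$
x\in\conv\{0,r_1e_1,\dots,r_je_j\}+\conv\{e_j,\dots,e_n\},
$$
and the volume of this set is the $j$-th term in \eqref{eq:cells}.
\end{proof}

For convex bodies $M,K$ and $t\geq0$, let $M\ominus tK=\{x:x+tK\subseteq M\}$.

\begin{lemma}\label{lem:erosion}
Let $K\subseteq\R^n$ be a convex body, let $L\subseteq\R^n$ be an $n$-dimensional simplex and let $r_1=V_1(K,L)/|L|$. There is $z\in\R^n$ such that $K\subseteq r_1L+z$ and
$$
L\ominus tK=(1-r_1t)L-tz\qquad\text{for }0\leq t<1/r_1.
$$
\end{lemma}

\begin{proof}
Let $u_0,\dots,u_n$ be the outer facet normals of $L$ and let $h$ denote support functions. The half-spaces $\langle x,u_i\rangle\leq h_K(u_i)$ define a simplex $\lambda L+z$ containing $K$, and $h_K(u_i)=\lambda h_L(u_i)+\langle z,u_i\rangle$. Since $V_1(K,L)$ depends on $K$ only through the numbers $h_K(u_i)$, we get $\lambda=r_1$. Finally, $x+tK\subseteq L$ means that $\langle x,u_i\rangle\leq h_L(u_i)-th_K(u_i)$ for all $i$, that is, $\langle x+tz,u_i\rangle\leq(1-r_1t)h_L(u_i)$ for all $i$.
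\end{proof}

For the next lemma we recall some facts from \cite{LM}. Let $X$ be a smooth irreducible complex projective variety of dimension $d$, with a flag $X=X_0\supset X_1\supset\dots\supset X_d$ of smooth irreducible subvarieties, $\dim X_i=d-i$. A non-zero section $s$ of a line bundle has a valuation $\nu(s)\in\mathbb Z_{\geq0}^d$. Its first entry is the order of vanishing of $s$ along $X_1$. To get the other entries, one divides $s$ by that power of an equation of $X_1$, restricts to $X_1$ and repeats. The Newton-Okounkov body $\Delta(D)\subseteq\R^d$ of an ample divisor $D$ is the closed convex hull of the points $\nu(s)/m$, where $m\geq1$ and $0\neq s\in H^0(X,mD)$. For ample divisors $D,D'$ the following properties hold.
\begin{itemize}
\item[(a)] $\Delta(D)$ is a convex body, and $d!\,|\Delta(D)|$ equals the intersection number $(D^d)$.
\item[(b)] $\Delta(D)+\Delta(D')\subseteq\Delta(D+D')$. If $D'-D$ is effective, then $\Delta(D')$ contains a translate of $\Delta(D)$.
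\item[(c)] $\{0\}^i\times\Delta(D|_{X_i})\subseteq\Delta(D)$ for $0\leq i\leq d-1$.
\end{itemize}
Property (a) is \cite[Theorem A]{LM}, and (b) follows from $\nu(ss')=\nu(s)+\nu(s')$. For (c), Serre's vanishing theorem shows that a high power $s^m$ of a non-zero section $s$ on $X_i$ extends to $X$, and the extension has valuation $(0,\dots,0,m\nu(s))$.

We use flags cut out by a very ample linear system. It is known that the body of that system is then a simplex (see \cite{AKL}), and the behavior of such flags under addition of divisors was studied in \cite{W}. We give the complete argument in the form that we need.

\begin{lemma}\label{lem:reduction}
Let $d\geq1$ and $l\in\{0,1\}$, and let $K,L,M,C\subseteq\R^{d+l}$ be convex bodies with $M\subseteq K\cap L$. There are convex bodies $K',L'\subseteq\R^d$ such that $L'$ is a simplex,
$$
V_j(K',L')=V(K[j],L[d-j],C[l])\qquad\text{for }0\leq j\leq d,
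$$
and $|K'\cap L'|\geq V(M[d],C[l])$.
\end{lemma}

\begin{proof}
Put $N=d+l$. Assume first that $K,L,M,C$ are lattice polytopes with the same smooth normal fan. They define very ample divisors $D_K,D_L,D_M,D_C$ on a smooth projective toric variety $Y$. The intersection numbers of these divisors are $N!$ times the corresponding mixed volumes, and $D_K-D_M$ and $D_L-D_M$ are effective (see \cite[Sections 3.4 and 5.4]{F}).

Let $X=Y$ if $l=0$, and let $X$ be a general member of the linear system of $D_C$ if $l=1$. By Bertini's theorem $X$ is smooth and irreducible, of dimension $d$. Let $A,B,G$ be the restrictions of $D_K,D_L,D_M$ to $X$. They are very ample, $A-G$ and $B-G$ are effective, and
$$
(A^jB^{d-j})=N!\,V(K[j],L[d-j],C[l]),\qquad (G^d)=N!\,V(M[d],C[l]).
$$
Choose general sections $s_1,\dots,s_{d-1}$ of $B$, put $X_i=\{s_1=\dots=s_i=0\}$ for $1\leq i\leq d-1$, and let $X_d$ be a point of the curve $X_{d-1}$. By Bertini's theorem again, this is a flag as above.

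We have $\nu(s_i)=e_i$ for $i\leq d-1$. The divisor $B|_{X_{d-1}}$ has degree $b=(B^d)$. Its body is contained in $[0,b]$ and has length $b$, so it is $[0,b]$. By (c),
$$
\Delta(B)\supseteq\conv\{0,e_1,\dots,e_{d-1},be_d\}.
$$
By (a) both sides have the same volume, so $\Delta(B)$ is this simplex.

For $1\leq j\leq d-1$, the body $\Delta(A)$ contains $\{0\}^{d-j}\times\Delta(A|_{X_{d-j}})$, which has $j$-dimensional volume $(A^jB^{d-j})/j!$. The body $\Delta(B)$ contains $\conv\{0,e_1,\dots,e_{d-j}\}$. Monotonicity and \eqref{eq:orthogonal} give
\begin{equation}\label{eq:preserved}
d!\,V_j(\Delta(A),\Delta(B))\geq(A^jB^{d-j}),
\end{equation}
and by (a) this is also true for $j=0$ and $j=d$. On the other hand, (a) and (b) give
$$
\sum_{j=0}^d\binom dj d!\,V_j(\Delta(A),\Delta(B))\leq d!\,|\Delta(A+B)|=\sum_{j=0}^d\binom dj(A^jB^{d-j}).
$$
Hence \eqref{eq:preserved} is an equality for every $j$. By (b), suitable translates of $\Delta(A)$ and $\Delta(B)$ contain $\Delta(G)$. Dilating these translates by $(d!/N!)^{1/d}$ we obtain $K'$ and $L'$. By homogeneity, the lemma also holds for rational polytopes with the same smooth normal fan.

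In general, approximate the four bodies by rational polytopes, $M$ from the inside and the others from the outside. The four normal fans have a common refinement which is smooth and is the normal fan of a lattice polytope $P$ (see \cite[Section 11.1]{CLS}). Adding $\varepsilon P$ to all four polytopes, with $\varepsilon>0$ small and rational, preserves the inclusions and puts us in the previous case.

In this way we get pairs $(K'_m,L'_m)$, with $L_m'$ a simplex, whose mixed volumes converge to the required positive values and which satisfy $\liminf|K'_m\cap L'_m|\geq V(M[d],C[l])$. After volume-preserving affine maps we may assume that $L'_m=\lambda_mS$, and then $\lambda_m$ has a positive limit. The body $K'_m$ meets $L'_m$, and its diameter is bounded independently of $m$ by Lemma \ref{lem:erosion}. By Blaschke's selection theorem a subsequence of $(K_m',L_m')$ converges to a pair $(K',L')$. The mixed volumes and the volume of the intersection pass to the limit, so this pair has the stated properties.
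\end{proof}

The remaining lemmas serve to estimate $|S_r\cap S|$. For $t\in[0,1]$ and $\varphi\in[0,\pi/2)$ let
$$
\kappa(t)=\frac{4t}{(1+t)^2},\qquad g_t(\varphi)=\frac{1}{(1+t)\sqrt{1-\kappa(t)\sin^2\varphi}}.
$$
Note that $0\leq\kappa(t)\leq1$ and that $g_t$ is non-decreasing. For real $m\geq0$ put
$$
\omega_m=\frac2\pi\int_0^{\pi/2}(2\cos\varphi)^m\,d\varphi,\qquad
\E_m[f]=\frac{2}{\pi\omega_m}\int_0^{\pi/2}f(\varphi)(2\cos\varphi)^m\,d\varphi.
$$
Thus $\E_m$ is the expectation with respect to a probability measure, and $\omega_{2j}=\binom{2j}{j}$ for integers $j\geq0$.

\begin{lemma}\label{lem:Fourier}
Let $r\in(0,\infty)^n$, $a_j=\min\{1,1/r_j\}$, $b_j=\min\{1,r_j\}$, $\eta_j=\min\{r_j,1/r_j\}$ and
$$
F(r)=\int_{[0,\infty)^n}e^{-\max\{\langle a,x\rangle,\langle b,x\rangle\}}\,dx.
$$
Then $n!\,|S_r\cap S|=b_1\cdots b_n\,F(r)$ and $F(r)\leq\omega_n\E_n[g_{\eta_1}\cdots g_{\eta_n}]$.
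\end{lemma}

\begin{proof}
Integration over level sets shows that
\begin{equation}\label{eq:Fvolume}
F(r)=n!\,|\{x\in[0,\infty)^n:\langle a,x\rangle\leq1,\ \langle b,x\rangle\leq1\}|.
\end{equation}
Since $b_j/a_j=r_j$, the map $x\mapsto(b_jx_j)_j$ takes this set onto $S_r\cap S$. This proves the identity.

The characteristic function of the Cauchy distribution gives, for real $u,v$,
$$
e^{-\max\{u,v\}}=e^{-\frac{u+v}{2}}e^{-\frac{|u-v|}{2}}=\frac1\pi\int_{-\pi/2}^{\pi/2}e^{-\frac{u+v}{2}-\mathrm{i}\frac{u-v}{2}\tan\varphi}\,d\varphi.
$$
By Fubini's theorem,
$$
F(r)=\frac1\pi\int_{-\pi/2}^{\pi/2}\prod_{j=1}^n\frac{2\cos\varphi}{(a_j+b_j)\cos\varphi+\mathrm{i}(a_j-b_j)\sin\varphi}\,d\varphi.
$$
As $\{a_j,b_j\}=\{1,\eta_j\}$, the $j$-th denominator has modulus $1/g_{\eta_j}(|\varphi|)$, and the inequality follows.
\end{proof}

\begin{lemma}\label{lem:Chebyshev}
Let $t\in[0,1]$ and $\kappa(t)\leq\alpha\leq m$. For every non-negative non-decreasing function $f$ on $[0,\pi/2)$,
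$$
\E_m[g_tf]\leq\E_m[g_t]\,\E_{m-\alpha}[f].
$$
\end{lemma}

\begin{proof}
Write $\kappa=\kappa(t)$. In the variable $s=\sin^2\varphi$, the logarithmic derivative of $g_t\cos^\alpha$ is $\frac{\kappa}{2(1-\kappa s)}-\frac{\alpha}{2(1-s)}\leq0$. So $g_t\cos^\alpha$ is non-increasing, and Chebyshev's integral inequality yields
$$
\E_{m-\alpha}[g_t f\cos^\alpha]\leq\E_{m-\alpha}[g_t\cos^\alpha]\,\E_{m-\alpha}[f].
$$
Now divide by $\E_{m-\alpha}[\cos^\alpha]$.
\end{proof}

\begin{lemma}\label{lem:one}
Let $t\in[0,1]$. Then $\E_2[g_t^2]=(1+t)^{-1}$ and, for every real $m\geq3$,
$$
\E_m[g_t]\leq\left(1+\frac{m}{m+2}\,t\right)^{-1}.
$$
\end{lemma}

\begin{proof}
The identity is clear for $t=1$. For $t<1$ and $z=e^{2\mathrm{i}\varphi}$ we have
$$
2g_t(\varphi)\cos\varphi=\left|\frac{1+z}{1+tz}\right|=\Big|1+(1-t)\sum_{j\geq1}(-t)^{j-1}z^j\Big|.
$$
Parseval's identity gives $\omega_2\E_2[g_t^2]=1+\frac{(1-t)^2}{1-t^2}=\frac{2}{1+t}$, and $\omega_2=2$.

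Now let $m\geq3$, $\kappa=\kappa(t)$ and $\beta_j=4^{-j}\binom{2j}{j}$. By the binomial series,
$$
(1+t)\E_m[g_t]=1+\sum_{j\geq1}\beta_j\sigma_j\kappa^j,\qquad\text{where }\ \sigma_j=\E_m[\sin^{2j}]=\prod_{i=0}^{j-1}\frac{2i+1}{m+2+2i}.
$$
We have $\sigma_1=\frac1{m+2}$. For $j\geq2$ the sequence $(2j-1)\sigma_j$ is non-increasing, because $(2j+1)^2\leq(2j-1)(2j+5)\leq(2j-1)(m+2+2j)$. Therefore, for $j\geq2$,
$$
(2j-1)\sigma_j\leq3\sigma_2=\frac{9}{(m+2)(m+4)}\leq\frac1{m+2}+\frac{2}{(m+2)^2},
$$
where the last inequality amounts to $(m-2)(m+1)\geq0$. The number $y=1-\sqrt{1-\kappa}=\frac{2t}{1+t}$ satisfies
$$
y=\sum_{j\geq1}\frac{\beta_j}{2j-1}\kappa^j,\qquad y^2=2y-\kappa=2\sum_{j\geq2}\frac{\beta_j}{2j-1}\kappa^j.
$$
Comparing coefficients we obtain
$$
(1+t)\E_m[g_t]\leq1+\frac{y}{m+2}+\frac{y^2}{(m+2)^2}\leq\left(1-\frac{y}{m+2}\right)^{-1}=\frac{1+t}{1+\frac{m}{m+2}t},
$$
as claimed.
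\end{proof}

Define $\gamma_1=\gamma_2=\frac13$ and $\gamma_m=\frac{m}{m+2}$ for integers $m\geq3$.

\begin{lemma}\label{lem:product}
Let $n\geq2$ and $t_1,\dots,t_n\in[0,1]$. Then
\begin{equation}\label{eq:product}
\E_n[g_{t_1}\cdots g_{t_n}]\leq\prod_{i=1}^n(1+\gamma_{n+1-i}t_i)^{-1}.
\end{equation}
If $n\geq4$, then also
\begin{equation}\label{eq:productrefined}
\E_n[g_{t_1}\cdots g_{t_n}]\leq\big(1+\gamma_n(t_1+t_2)\big)^{-1}\prod_{i=3}^n(1+\gamma_{n+1-i}t_i)^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
For $n=2$, inequality \eqref{eq:product} follows from the Cauchy-Schwarz inequality, the identity in Lemma \ref{lem:one} and the bound $\sqrt{1+t}\geq1+t/3$ on $[0,1]$. For $n\geq3$ it follows by induction, using Lemma \ref{lem:Chebyshev} with $\alpha=1$ and Lemma \ref{lem:one}.

Let $n\geq4$ and $\kappa=\kappa(t_1)$. We apply Lemma \ref{lem:Chebyshev} twice, first with $\alpha=\kappa$ and then with $\alpha=2-\kappa\geq1$. This gives
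$$
\E_n[g_{t_1}\cdots g_{t_n}]\leq\E_n[g_{t_1}]\,\E_{n-\kappa}[g_{t_2}]\,\E_{n-2}[g_{t_3}\cdots g_{t_n}].
$$
The last factor is bounded by \eqref{eq:product}. Since $n-\kappa\geq3$, Lemma \ref{lem:one} bounds the first two by $(1+\gamma_nt_1)^{-1}$ and $(1+\gamma't_2)^{-1}$, where $\gamma'=\frac{n-\kappa}{n-\kappa+2}$. From $\kappa\leq4t_1$ we get
$$
\frac{\gamma_n}{\gamma'}=1+\frac{2\kappa}{(n+2)(n-\kappa)}\leq1+\frac{8t_1}{3(n+2)}\leq1+\gamma_nt_1.
$$
Hence $(1+\gamma_nt_1)(1+\gamma't_2)\geq1+\gamma_nt_1+\gamma_nt_2$, which proves \eqref{eq:productrefined}.
\end{proof}

\section{The largest intersection for prescribed mixed volumes}\label{sec:comparison}

This section is devoted to Theorem \ref{thm:comparison}. We use the classical formula for the volume in terms of inner parallel bodies (see \cite[Section 7.5]{Sc}). If $M,K\subseteq\R^n$ are convex bodies and $\rho=\max\{t:M\ominus tK\neq\emptyset\}$, then $M\ominus tK$ is a convex body for $0\leq t<\rho$, and
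\begin{equation}\label{eq:inner}
|M|=n\int_0^\rho V\big((M\ominus tK)[n-1],K\big)\,dt.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:comparison}]
We argue by induction on $n$. For $n=1$ the statement is $|K\cap L|\leq\min\{|K|,|L|\}$. Let $n\geq2$ and write $V_j=V_j(K,L)$. We may assume that $|K\cap L|>0$. Lemma \ref{lem:reduction}, with $l=0$ and $M=K\cap L$, replaces $(K,L)$ by a pair with the same mixed volumes and an intersection at least as large, in which the second body is a simplex. So we may also assume that $L$ is a simplex.

Let $M=K\cap L$ and let $\rho$ be as in \eqref{eq:inner}. Both $K$ and $L$ contain a translate of $\rho K$. Thus $\rho\leq1$ and $\rho V_1\leq V_0$, that is,
$$
\rho\leq\tau:=\min\{1,1/r_1\}.
$$
Fix $0\leq t<\rho$. We have $K\ominus tK=(1-t)K$, and Lemma \ref{lem:erosion} describes $L\ominus tK$. Therefore
$$
M\ominus tK\subseteq(1-t)K\cap\big((1-r_1t)L-tz\big).
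$$
Apply Lemma \ref{lem:reduction} to these three bodies, with $d=n-1$, $l=1$ and $C=K$. We get convex bodies $K',L'\subseteq\R^{n-1}$ with $V((M\ominus tK)[n-1],K)\leq|K'\cap L'|$ and
$$
V_j(K',L')=(1-t)^j(1-r_1t)^{n-1-j}\,V_{j+1},\qquad 0\leq j\leq n-1.
$$
In particular $|L'|=(1-r_1t)^{n-1}V_1$, and the sequence of ratios of $(K',L')$ is $\frac{1-t}{1-r_1t}(r_2,\dots,r_n)$.

Let $T_r$ and $T$ be the facets of $S_r$ and $S$ in the hyperplane $x_1=0$, which we identify with $\R^{n-1}$. The induction hypothesis for $(K',L')$ gives
$$
V\big((M\ominus tK)[n-1],K\big)\leq(n-1)!\,V_1\,\big|(1-t)T_r\cap(1-r_1t)T\big|_{n-1}.
$$
For $0\leq t\leq\tau$, the set on the right is a translate of the section of $S_r\cap S$ by the hyperplane $x_1=r_1t$. By \eqref{eq:inner} and Fubini's theorem,
\begin{align*}
|K\cap L|&\leq n!\,V_1\int_0^\tau\big|S_r\cap S\cap\{x_1=r_1t\}\big|_{n-1}\,dt\\
&=n!\,\frac{V_1}{r_1}\,|S_r\cap S|=|L|\,\frac{|S_r\cap S|}{|S|}.\qedhere
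\end{align*}
\end{proof}

\section{Volume estimates for sums and convex hulls of convex bodies}\label{sec:estimates}

Here we prove Theorems \ref{thm:sum}, \ref{thm:hull} and \ref{thm:stability}. The three proofs start in the same way. Write $V_j=V_j(K,L)$ and $r_j=V_j/V_{j-1}$, and let $k$ be the number of indices with $r_j\geq1$. Then $V_k=\max_jV_j$. In the notation of Lemma \ref{lem:Fourier} we have $b_1\cdots b_n=r_{k+1}\cdots r_n=|K|/V_k$, so Theorem \ref{thm:comparison} becomes
\begin{equation}\label{eq:key}
|K\cap L|\,V_k\leq F(r)|K||L|,
\end{equation}
with equality for the pair $(S_r,S)$.

Let $1\geq t_1\geq\dots\geq t_n>0$ be the numbers $\eta_j=\min\{r_j,1/r_j\}$ in non-increasing order. Lemma \ref{lem:Fourier} says that
\begin{equation}\label{eq:Fbound}
F(r)\leq\omega_n\E_n[g_{t_1}\cdots g_{t_n}].
\end{equation}
For $j>k$ we have $V_j/V_k=\eta_{k+1}\cdots\eta_j\leq\eta_j$. For $j<k$ we have $V_j/V_k=\eta_{j+1}\cdots\eta_k\leq\eta_{j+1}$. Hence, in a suitable order,
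\begin{equation}\label{eq:domination}
\text{the numbers }\ \frac{V_0}{V_k},\dots,\frac{V_n}{V_k}\ \text{ are bounded by }\ 1,t_1,\dots,t_n.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:sum}]
Suppose first that $n\leq2$, so that $c_n=2^n$. If $k=0$ or $k=n$, then $|K+L|\leq2^n\max\{|K|,|L|\}$ and $|K\cap L|\leq\min\{|K|,|L|\}$, which is enough. The remaining case is $n=2$, $k=1$. Then $|K+L|=V_1(2+\eta_1+\eta_2)$. The set in \eqref{eq:Fvolume} has vertices $0$, $e_1$, $e_2$ and $(1-\eta_2,1-\eta_1)/(1-\eta_1\eta_2)$, so $F(r)=(2-\eta_1-\eta_2)/(1-\eta_1\eta_2)$. By \eqref{eq:key},
$$
\frac{|K\cap L||K+L|}{|K||L|}\leq\frac{4-(\eta_1+\eta_2)^2}{1-\eta_1\eta_2}\leq4.
$$

From now on let $n\geq3$. The numbers $\binom nj/\binom np$, in non-increasing order, are
$$
w_i=\binom{n}{\lfloor(n-i)/2\rfloor}\Big/\binom np,\qquad0\leq i\leq n.
$$
By \eqref{eq:key}, \eqref{eq:domination} and the rearrangement inequality,
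\begin{equation}\label{eq:linear}
\frac{|K\cap L||K+L|}{|K||L|}\leq\binom np\Big(1+\sum_{i=1}^nw_it_i\Big)F(r).
\end{equation}
We claim that
\begin{equation}\label{eq:weights}
w_i\leq\gamma_{n+1-i}\qquad\text{if $n$ is even and $i\geq3$, or $n$ is odd and $i\geq2$.}
\end{equation}
Indeed, put $j=\lfloor(n-i)/2\rfloor$ and $m=n+1-i$. In both cases $n\geq2j+3$, so
$$
w_i\leq\binom nj\Big/\binom{n}{j+1}=\frac{j+1}{n-j}\leq\frac{j+1}{j+3}.
$$
If $m\leq2$, then $j=0$ and this equals $\gamma_m$. If $m\geq3$, it is at most $\gamma_m$ because $j+1\leq m$.

If $n=2p$, then $w_1=w_2=\frac{p}{p+1}=\gamma_n$. From \eqref{eq:Fbound}, \eqref{eq:productrefined} and \eqref{eq:weights} we obtain
$$
F(r)\leq\frac{\omega_{2p}}{(1+w_1t_1+w_2t_2)\prod_{i=3}^n(1+w_it_i)}<\frac{\binom{2p}{p}}{1+\sum_{i=1}^nw_it_i}.
$$
So the right-hand side of \eqref{eq:linear} is smaller than $\binom{2p}{p}^2=c_n$.

If $n=2p+1$, then $w_1=1$. In \eqref{eq:Fbound} we use the pointwise bound $g_{t_1}(\varphi)\cos\varphi\leq(1+t_1)^{-1}$, and then we apply \eqref{eq:product} and \eqref{eq:weights}. This gives
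$$
F(r)\leq\frac{2\omega_{2p}}{1+t_1}\,\E_{n-1}[g_{t_2}\cdots g_{t_n}]\leq\frac{2\omega_{2p}}{\prod_{i=1}^n(1+w_it_i)}<\frac{2\binom{2p}{p}}{1+\sum_{i=1}^nw_it_i}.
$$
So the right-hand side of \eqref{eq:linear} is smaller than $2\binom{2p+1}{p}\binom{2p}{p}=c_n$.

It remains to see that $c_n$ cannot be improved, for any $n\geq1$. Let $0<\varepsilon<1$. Let the first $p$ entries of $r$ be $1/\varepsilon$ and the last $p$ entries be $\varepsilon$, and put $r_{p+1}=1$ if $n$ is odd. As $\varepsilon\to0$, monotone convergence gives
$$
F(r)\longrightarrow\int_{[0,\infty)^{2p}}e^{-\max\{x_1+\dots+x_p,\ x_{p+1}+\dots+x_{2p}\}}\,dx=\frac{(2p)!}{p!\,p!}.
$$
For odd $n$, the middle variable only contributes the factor $\int_0^\infty e^{-x}dx=1$. The pair $(S_r,S)$ gives equality in \eqref{eq:key}, and it has $V_p=V_q=V_k$ by Lemma \ref{lem:Shephard}. Keeping only the middle term, or the two middle terms, in the expansion of $|S_r+S|$ we get $|S_r+S|\geq\binom{2q}{q}V_k$. Therefore
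$$
\frac{|S_r\cap S||S_r+S|}{|S_r||S|}\geq\binom{2q}{q}F(r)\longrightarrow c_n.
$$

Finally, replace $S_r$ and $S$ by the cross-polytopes $\conv\{\pm r_je_j\}$ and $\conv\{\pm e_j\}$. The volumes of the two bodies and of their intersection are multiplied by $2^n$, and the volume of the sum by at least $2^n$. So the quotient does not decrease.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hull}]
Let $n\geq2$ and $K\cap L\neq\emptyset$. The convex hull of $K\times\{1\}$ and $L\times\{0\}$ in $\R^{n+1}$ has volume
$$
\int_0^1|sK+(1-s)L|\,ds=\frac1{n+1}\sum_{j=0}^nV_j.
$$
The length of its chords parallel to $e_{n+1}$ is a concave function on $\conv(K\cup L)$ which takes the value $1$. Comparison with a cone shows that the volume is at least $|\conv(K\cup L)|/(n+1)$. Together with \eqref{eq:domination}, this gives
$$
|\conv(K\cup L)|\leq\sum_{j=0}^nV_j\leq V_k\Big(1+\sum_{i=1}^nt_i\Big).
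$$

Put $\bar\gamma=\frac1n\sum_{m=1}^n\gamma_m\leq1$. Both $\gamma_{n+1-i}$ and $t_i$ are non-increasing in $i$, so Chebyshev's sum inequality gives $\sum_i\gamma_{n+1-i}t_i\geq\bar\gamma\sum_it_i$. By \eqref{eq:key}, \eqref{eq:Fbound} and \eqref{eq:product},
$$
\frac{|K\cap L||\conv(K\cup L)|}{|K||L|}\leq\omega_n\frac{1+\sum_it_i}{1+\bar\gamma\sum_it_i}\leq\frac{\omega_n}{\bar\gamma}.
$$
Since $1-\gamma_m\leq2/m$, we have $\bar\gamma=1-O(\frac{\log n}{n})$. Moreover $\omega_n=\binom np$ for even $n$, and $\omega_n\leq2\omega_{n-1}=\frac{n+1}{n}\binom np$ for odd $n$. The upper bound follows.

For the lower bound, let the first $p$ entries of $r$ be $1/\varepsilon$ and the other $q$ entries be $\varepsilon$. Then $\conv(S_r\cup S)$ is a simplex of volume $V_p(S_r,S)$. By the equality case of \eqref{eq:key}, the quotient for $(S_r,S)$ is $F(r)$, which tends to $n!/(p!\,q!)$ as $\varepsilon\to0$. As before, passing to cross-polytopes does not decrease the quotient.
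\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stability}]
The first inequality holds because $|(K+L)/2|$ is an average of the $V_j$. Put $\delta=n^{-1/2}\log V_k\geq0$. Since $V_0=V_n=1$, we have $\eta_1\cdots\eta_n=V_k^{-2}$. Let
$$
y_j=\frac{(1-\eta_j)^2}{4\eta_j}=\sinh^2\left(\frac{\log\eta_j}{2}\right).
$$
Then $\sum_jy_j\geq\frac14\sum_j\log^2\eta_j\geq\delta^2$ by the Cauchy-Schwarz inequality. Also
$$
2\sqrt{\eta_j}\,g_{\eta_j}(\varphi)\cos\varphi=\left(1+\frac{y_j}{\cos^2\varphi}\right)^{-1/2}.
$$
Hence \eqref{eq:key} and \eqref{eq:Fbound} yield
\begin{align*}
|K\cap L|&\leq\frac2\pi\int_0^{\pi/2}\prod_{j=1}^n\left(1+\frac{y_j}{\cos^2\varphi}\right)^{-1/2}d\varphi\\
&\leq\frac2\pi\int_0^{\pi/2}\frac{\cos\varphi}{\sqrt{\cos^2\varphi+\delta^2}}\,d\varphi=1-\frac2\pi\arctan\delta.
\end{align*}
As $|K\triangle L|=2-2|K\cap L|$, this says that $\delta\leq\tan(\frac\pi4|K\triangle L|)$.
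\end{proof}

\begin{rmk}
The order $\sqrt n$ in Theorem \ref{thm:stability} is optimal. Let $n\geq2$, take $r$ as in the proof of Theorem \ref{thm:sum} with $\varepsilon=e^{-\lambda}$, and let $K,L$ be the dilates of $S_r,S$ of volume $1$. Then $V_j=e^{\lambda\min\{j,n-j\}}$. If $\xi$ is a binomial random variable with parameters $n$ and $\frac12$, Jensen's inequality gives
$$
\log\left|\frac{K+L}{2}\right|\geq\lambda\left(\frac n2-\E\left|\xi-\frac n2\right|\right)\geq\lambda\,\frac{n-\sqrt n}{2}.
$$
Let $\zeta$ be the difference of two independent sums of $p$ independent standard exponential variables, so that $\E\zeta^2=2p\leq n$. As $\lambda\to0$,
$$
|K\triangle L|=\int_{[0,\infty)^n}\big|e^{-\sum_jx_j/r_j}-e^{-\sum_jx_j}\big|\,dx=\lambda\,\E|\zeta|+o(\lambda)\leq\lambda\sqrt n+o(\lambda).
$$
So the quotient of $\log|(K+L)/2|$ by $|K\triangle L|$ is at least $\frac12(\sqrt n-1)-o(1)$.
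\end{rmk}

\end{document}
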